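\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diffc}{\mathrm{Diff}_c^{\infty}}
\newcommand{\arcsinh}{\operatorname{arcsinh}}
\newcommand{\vs}{\vspace{0.25cm}}

\begin{document}

\title{On the sharp regularity for actions of nilpotent groups:\\
dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that every finitely generated, torsion-free nilpotent group embeds into the group of compactly supported $C^\infty$ diffeomorphisms of the plane, and hence acts faithfully and smoothly on every manifold of dimension at least 2. Thus the Plante-Thurston theorem has no analogue beyond dimension 1, and Ghys' theorem on nilpotent groups of real-analytic diffeomorphisms of the sphere fails in class $C^\infty$.
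\end{abstract}

\section*{Introduction}

The question behind this article is the following one:

\vs

\textit{To what extent do the dimension of a compact manifold and the smoothness of a faithful action on it restrict the algebraic structure of the group that acts?}

\vs

For nilpotent groups in dimension 1, the answer is now very precise. Plante and Thurston \cite{PT} showed that nilpotent groups of $C^2$ diffeomorphisms of $[0,1]$ are Abelian, whereas Farb and Franks \cite{FF} built faithful $C^1$ actions of all finitely generated, torsion-free nilpotent groups. The range between $C^1$ and $C^2$ was explored in \cite{CJN,parkhe}. Let $N_d$ denote the group of unipotent lower triangular $d$-by-$d$ integer matrices. Jorquera, Navas and Rivas \cite{JNR} proved that the critical regularity for faithful actions of $N_4$ on the interval is $1+1/2$, and Escayola and Rivas \cite{ER} obtained the value $1+1/n$ for the Heisenberg group of dimension $2n+1$. Recently, Escayola and Kleptsyn \cite{EK} found an algebraic formula that covers every finitely generated, torsion-free nilpotent group, both on the interval and on the circle. This leaves the higher-dimensional case.

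\vs

\noindent{\bf Problem.} {\em Given a finitely generated, torsion-free nilpotent group $G$ and a compact manifold $M$ of dimension at least $2$, find the supremum of the numbers $r$ for which $G$ acts faithfully on $M$ by $C^r$ diffeomorphisms.}

\vs

Three known theorems suggest that, as in dimension 1, enough smoothness should bound the derived length of $G$ in terms of $M$. Epstein and Thurston \cite{ET} proved that a connected nilpotent Lie group acting faithfully on an $m$-manifold has derived length at most $m$. Ghys \cite{ghys} proved that nilpotent groups of real-analytic diffeomorphisms of $\mathrm{S}^2$ are metabelian. Franks and Handel \cite{FH} proved that a nilpotent group of smooth area-preserving diffeomorphisms of a closed oriented surface, all isotopic to the identity, is virtually Abelian. In the other direction, actions on the interval induce actions on any manifold (compare \cite{FRV}), but only of class $C^{1+\alpha}$, with $\alpha$ depending on the group. As far as we know, no compact manifold was known to carry faithful $C^2$ actions of all the groups $N_d$.

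We solve the Problem by showing that there is no obstruction at all. We write $\Diffc(M)$ for the group of $C^\infty$ diffeomorphisms with compact support in the interior of $M$.

\vs

\noindent{\bf Theorem A.} {\em Let $M$ be any manifold of dimension at least $2$. Every finitely generated, torsion-free nilpotent group embeds into $\Diffc(M)$. Moreover, the images of a given finite generating set can be taken arbitrarily $C^\infty$-close to the identity.}

\vs

In particular, the groups of $C^\infty$ diffeomorphisms of the disc and of the sphere contain nilpotent subgroups of every derived length. The regularity is sharp: for $d\geq 5$ the group $N_d$ is not metabelian, so by Ghys' theorem it has no faithful real-analytic action on $\mathrm{S}^2$.

The same proof determines which groups of polynomial growth act smoothly with compact support.

\vs

\noindent{\bf Theorem B.} {\em Let $m\geq 2$. A finitely generated, virtually nilpotent group embeds into $\Diffc(\R^m)$ if and only if it embeds into $\mathrm{Homeo}_+([0,1])$.}

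\vs

Since the actions of Theorem A are close to the trivial one, infinitely many of them can be put side by side, as is done in \cite{FF} in class $C^1$. This gives the

\vs

\noindent{\bf Corollary.} {\em If $\dim M\geq 2$, then $\Diffc(M)$ contains every finitely generated, residually torsion-free nilpotent group.}

\vs

This applies, for instance, to the pure braid groups \cite{FR} and to the Torelli groups of closed surfaces of genus at least 3 (see \cite{FF}). All these statements concern abstract embeddings, and we make no claim about smoothing a prescribed topological action. Our actions have wandering domains, so they also leave open the volume-preserving version of the Problem in dimension 3 and higher.

\vs

Let us describe the proof. Write $G=H\rtimes\Z$, and suppose that $H$ already acts on a disc. The usual way of extending the action is to let a generator $f$ of $\Z$ move the disc along an infinite orbit, and to copy the action of $H$ onto each image. As the images shrink, the higher derivatives of the copies blow up, unless the iterates of $f$ distort the disc so as to conjugate $H$ extremely close to the identity. In dimension 1, control of distortion forbids this. In dimension 2 it can be arranged, provided that $H$ can be conjugated towards the identity by small steps, with an error that decays faster than any power of the number of steps. We call such groups {\em rapidly reducible}. The main point is that the resulting action of $G$ is again rapidly reducible, so that the construction can be repeated without increasing the dimension.

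The fact that long orbits of a map close to the identity can produce arbitrary distortion is due to Turaev \cite{turaev} and to Berger, Gourmelon and Helfter \cite{BGH}. We borrow three ideas from \cite{BGH}: spreading translation-invariant maps along the orbit of a small translation, amplifying a tiny perturbation by means of a transverse contraction, and reaching general maps through Fourier series. No result of these papers is used, since we need polynomial bounds on the number of operations and a control of the conjugacies between the actions obtained.

The plan is the following. In \S\ref{sec reducible}, we define rapidly reducible groups, state the inductive step (Theorem \ref{thm step}), and deduce from it the results above. In \S\ref{sec periodic}, we show that a rapid reduction can be carried out by maps of a special form that commute with a translation. In \S\ref{sec embedding}, we use these maps to prove Theorem \ref{thm step}.

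Unless otherwise stated, diffeomorphisms are of class $C^\infty$ and preserve orientation.

\section{Rapidly reducible groups}
\label{sec reducible}

\subsection{Notation and elementary estimates}

We denote by $B(r)$ the closed disc of radius $r$ centered at the origin of $\R^2$. For a smooth map $v$ with values in $\R^2$, we let $|v|_{k,z}$ be the largest Euclidean norm of a partial derivative of $v$ of order $0,\ldots,k$ at the point $z$, and $\|v\|_k:=\sup_z|v|_{k,z}$. For $g:\R^2\to\R^2$, we put
$$d_k(g):=\|g-\id\|_k.$$
If $d_1(g)\leq 1/4$, then $g-\id$ is $\frac12$-Lipschitz, so $g$ is a diffeomorphism whose Jacobian lies in $[1/4,9/4]$. Constants, including those implicit in $O(\cdot)$, are always allowed to depend on the order $k$ of differentiation.

\begin{lem}\label{lem calculus}
For each $k\geq 1$ there are positive constants $C_k,\delta_k$ with the following properties.
\begin{enumerate}
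\item[(a)] If $g_l=\id+v_l$ for $1\leq l\leq \ell$, and $s:=\sum_l\|v_l\|_{k+1}\leq\delta_k$, then
$$\Big\|g_\ell\cdots g_1-\id-\sum_l v_l\Big\|_k\leq C_k s^2
\qquad\mbox{and}\qquad d_k(g_\ell\cdots g_1)\leq 2s.$$
\item[(b)] Let $\Phi$ be a diffeomorphism from a convex open set $U\subset\R^2$ onto an open subset of $\R^2$. Suppose that its derivatives of orders $1,\ldots,k+1$ are bounded by $A\geq 2$ and that its Jacobian is at least $1/A$. Then the derivatives of $\Phi^{-1}$ of orders $1,\ldots,k$ are bounded by $A^{C_k}$. Moreover, if $d_k(g)\leq 1$ and both $z$ and $g(z)$ lie in $U$, then
$$|\Phi g\Phi^{-1}-\id|_{k,\Phi(z)}\leq A^{C_k}d_k(g).$$
\end{enumerate}
\end{lem}

\noindent{\em Proof:} Both parts rely on the formula
\begin{equation}\label{eq taylor}
v\circ(\id+w)-v=\int_0^1\big(Dv\circ(\id+\tau w)\big)\,w\;d\tau .
\end{equation}
It gives $\|v\circ(\id+w)-v\|_k\leq C\|v\|_{k+1}\|w\|_k$ whenever $\|w\|_k\leq 1$, for some $C=C(k)\geq 1$. For (a), take $\delta_k:=1/(2C)$ and $w_l:=g_l\cdots g_1-\id$, so that $w_l=w_{l-1}+v_l\circ(\id+w_{l-1})$. If $\|w_{l'}\|_k\leq 2s$ for all $l'<l$, then
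$$\|w_l-(v_1+\cdots+v_l)\|_k\leq 2Cs^2\leq s,$$
hence $\|w_l\|_k\leq 2s$. This proves (a) by induction.

The first claim of (b) follows by repeatedly differentiating the identity $D(\Phi^{-1})=(D\Phi)^{-1}\circ\Phi^{-1}$ and using Cramer's rule. For the second one, write $\Phi g\Phi^{-1}-\id=(\Phi g-\Phi)\circ\Phi^{-1}$, and apply (\ref{eq taylor}) near $z$ with $v=\Phi$ and $w=g-\id$. $\hfill\square$

\vs

We say that a sequence of real numbers $(\varepsilon_n)$ is {\em rapid} if $n^A\varepsilon_n\to 0$ for every $A$. A sequence $(g_n)$ of diffeomorphisms of $\R^2$ is {\em negligible} if $(d_k(g_n))$ is rapid for every $k$. By Lemma \ref{lem calculus}(a), the termwise product of two negligible sequences is negligible.

The next lemma provides a scale that grows faster than any polynomial, yet too slowly to affect a given family of rapid sequences.

\begin{lem}\label{lem scale}
Given countably many rapid sequences, there is a sequence $(r_n)_{n\geq 1}$ with $r_1=100$ such that:
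\begin{enumerate}
\item[(i)] $100\leq r_n/n\leq r_{n+1}-r_n\leq r_n$ for all $n$;
\item[(ii)] the sequence $(1/r_n)$ is rapid;
\item[(iii)] the sequence $(r_n^A\varepsilon_n)$ is rapid for every $A>0$ and every $(\varepsilon_n)$ in the given family.
\end{enumerate}
\end{lem}

\noindent{\em Proof:} Enumerate the sequences as $(\varepsilon^{(p)}_n)$, $p\geq 1$. Choose integers $1=n_1<n_2<\cdots$ such that $|\varepsilon_n^{(p)}|\leq n^{-q^2}$ whenever $q\geq 2$, $p\leq q$ and $n\geq n_q$. Put $\omega_n:=q$ for $n_q\leq n<n_{q+1}$, and define $r_{n+1}:=(1+\omega_n/n)\,r_n$. Since $1\leq\omega_n\leq n$, we get (i). For a positive integer $A$, we have $1+\omega_n/n\geq(1+1/n)^A$ as soon as $\omega_n\geq 2^A$. Hence $r_n/n^A$ is bounded away from zero for every $A$, which gives (ii). Finally, Bernoulli's inequality gives $r_n\leq 100\,n^{\omega_n}$. Thus $r_n^A|\varepsilon_n^{(p)}|\leq 100^A\,n^{A\omega_n-\omega_n^2}$ for large $n$, and (iii) follows. $\hfill\square$

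\vs

A finitely generated subgroup $H$ of $\Diffc(\R^2)$ will be called {\em rapidly reducible} if there are diffeomorphisms $g_1,g_2,\ldots$, supported in a common compact set, such that:
\begin{enumerate}
\item[(R1)] $d_k(g_n)=O(n^{-1/2})$ for every $k$;
\item[(R2)] for every $h\in H$, the sequence $(\phi_nh\phi_n^{-1})$ is negligible, where $\phi_n:=g_n\cdots g_1$ and $\phi_0:=\id$.
\end{enumerate}
This property is invariant under conjugacy by homotheties and translations. Condition (R1) is only a convenient normalization, as is shown by the next

\begin{lem}\label{lem subdivision}
Let $H$ be a finitely generated subgroup of $\Diffc(\R^2)$. For $n\geq 1$, let $(g_{n,s})_{s\in[0,1]}$ be smooth isotopies starting at the identity, all supported in a common compact set. Suppose that the Jacobians of the maps $g_{n,s}$ are uniformly bounded away from zero, and that for each $k\geq 1$ the derivatives of order $k$ of $(s,z)\mapsto g_{n,s}(z)$ are bounded by a polynomial in $n$. If {\em (R2)} holds for $g_n:=g_{n,1}$, then $H$ is rapidly reducible.
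\end{lem}

\noindent{\em Proof:} Apply Lemma \ref{lem scale} to the sequences $d_k(\phi_{n-1}h\phi_{n-1}^{-1})$, where $k\geq 1$ and $h\in H$, and let $R_n:=\lceil r_n\rceil$. Replace each $g_n$ by the block of $R_n$ consecutive terms
$$g_{n,l/R_n}\,g_{n,(l-1)/R_n}^{-1}=\id+\big(g_{n,l/R_n}-g_{n,(l-1)/R_n}\big)\circ g_{n,(l-1)/R_n}^{-1},\qquad 1\leq l\leq R_n.$$
In the new sequence, the index of such a term is at most $nR_n$. By Lemma \ref{lem calculus}(b), the value of $d_k$ on it is at most a polynomial in $n$ divided by $R_n$, which is $O((nR_n)^{-1/2})$ by (ii). This gives (R1).

The corresponding partial product is $g_{n,l/R_n}\phi_{n-1}$. Again by Lemma \ref{lem calculus}(b), for large $n$ it conjugates $h$ to a map on which $d_k$ is at most a polynomial in $n$ times $d_k(\phi_{n-1}h\phi_{n-1}^{-1})$. By (iii), this is $O((nR_n)^{-A})$ for every $A$, which gives (R2). $\hfill\square$

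\subsection{Reduction to cyclic extensions}

An automorphism $\alpha$ of a finitely generated group $H$ has {\em polynomial growth} if, for each $h\in H$, the word length of $\alpha^n(h)$ is bounded by a polynomial in $|n|$, where $n$ ranges over $\Z$. The rest of the article, from \S\ref{sec periodic} on, is devoted to the proof of the next

\begin{thm}\label{thm step}
If $H$ is rapidly reducible and $\alpha$ is an automorphism of $H$ of polynomial growth, then $H\rtimes_\alpha\Z$ is isomorphic to a rapidly reducible group.
\end{thm}

To apply it, we need a well-known algebraic fact. Recall that all subgroups of a finitely generated, virtually nilpotent group are finitely generated.

\begin{lem}\label{lem growth}
Let $G$ be finitely generated and virtually nilpotent, let $H$ be a normal subgroup, and let $t\in G$. Then conjugation by $t$ has polynomial growth on $H$.
\end{lem}

\noindent{\em Proof:} Let $N$ be a nilpotent normal subgroup of finite index in $G$, and choose $p\geq 1$ with $t^p\in N$. It suffices to bound the length in $H$ of $\beta^n(h)$ for $n\geq 0$ and $h\in H$, where $\beta$ is conjugation by $t^p$ or by $t^{-p}$. Put $H_0:=H$, $H_1:=H\cap N$, and $H_{l+1}:=[N,H_l]$ for $l\geq 1$. These groups are eventually trivial. If $h\in H_l$, then $u:=h^{-1}\beta(h)$ lies in $H_{l+1}$, and
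$$\beta^n(h)=h\,u\,\beta(u)\cdots\beta^{n-1}(u).$$
The bound follows by descending induction on $l$. $\hfill\square$

\vs

A group is {\em locally indicable} if each of its nontrivial finitely generated subgroups surjects onto $\Z$. Torsion-free nilpotent groups have this property.

\begin{prop}\label{prop nilpotent}
Every finitely generated, virtually nilpotent, locally indicable group $G$ is isomorphic to a rapidly reducible group.
\end{prop}

\noindent{\em Proof:} The trivial group is rapidly reducible. If $G$ is nontrivial, then it surjects onto $\Z$, so $G=H\rtimes\Z$, where $H$ satisfies the same hypotheses and has smaller Hirsch length. We conclude by induction, using Lemma \ref{lem growth} and Theorem \ref{thm step}. $\hfill\square$

\vs

\noindent{\em Proof of Theorem A:} For $M=\R^2$, the embedding is given by Proposition \ref{prop nilpotent}. Its conjugates by the maps $\phi_n$ are supported in a common compact set, and they converge to the trivial action in the $C^\infty$ topology. Every surface contains an open copy of $\R^2$. If $m:=\dim M\geq 3$, then $M$ contains an open copy of $\mathrm{S}^{m-2}\times\R^2$, on which we act through the second factor. In both cases, we extend the action by the identity. $\hfill\square$

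\vs

\noindent{\em Proof of Theorem B:} A countable group embeds into $\mathrm{Homeo}_+([0,1])$ if and only if it is left-orderable, and locally indicable groups are left-orderable; see \cite{GOD}. Conversely, amenable left-orderable groups are locally indicable \cite{morris}. In view of Proposition \ref{prop nilpotent} and the preceding proof, it only remains to recall why $\Diffc(\R^m)$ is locally indicable. Given a nontrivial finitely generated subgroup, the interior of its set of global fixed points is neither empty nor the whole of $\R^m$. At a boundary point of this open set, the group of germs is nontrivial and all derivatives equal the identity. By Thurston's stability theorem \cite{thurston}, a finitely generated group of $C^1$ germs with these two properties surjects onto $\Z$. $\hfill\square$

\vs

\noindent{\em Proof of the Corollary:} Let $G_1,G_2,\ldots$ be torsion-free nilpotent quotients that separate the elements of the group $G$, and fix a finite symmetric generating set of $G$. Choose pairwise disjoint open discs $\Delta_j$ in a bounded region of $\R^2$. By Theorem A, we can let $G_j$ act faithfully with support in $\Delta_j$ so that each generator $g$ acts by a map $g^{(j)}$ with $d_j(g^{(j)})\leq 2^{-j}$. The series $\id+\sum_j(g^{(j)}-\id)$ converges in every $C^k$ norm. Hence the union of these actions is an embedding of $G$ into $\Diffc(\R^2)$, which we transfer to $M$ as before. $\hfill\square$

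\begin{rem}
The hypothesis on $\alpha$ cannot be dropped from Theorem \ref{thm step}. Indeed, McCarthy \cite{mccarthy} showed that if $\alpha\in\mathrm{SL}(2,\Z)$ is hyperbolic, then no action of $\Z^2\rtimes_\alpha\Z$ on a compact manifold that is sufficiently $C^1$-close to the trivial one is faithful.
\end{rem}

\section{Making the reduction periodic}
\label{sec periodic}

Let $T(x,y):=(x+1,y)$. By a {\em move} we mean a diffeomorphism $E$ of $\R^2$ that commutes with $T$, equals the identity for $|y|\geq 2$, and satisfies $d_1(E)\leq 1/10$. In \S\ref{sec embedding} we will compress the $x$-axis by huge factors. A move keeps reasonable derivatives under such a compression if its displacement either does not depend on $x$ or is extremely small. The goal of this section is to show that moves of these two kinds are enough to perform a rapid reduction.

\begin{prop}\label{prop moves}
Let $H$ be rapidly reducible. After conjugating $H$ by a diffeomorphism of $\R^2$, there is a sequence of moves $E_i=\id+a_i+b_i$, $i\geq 1$, with the following properties, where $P_i:=E_i\cdots E_1$ and $P_0:=\id$.
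\begin{enumerate}
\item[\rm (P1)] Each $a_i$ depends only on $y$. For every $k$, the sequence $(\|a_i\|_k)$ is bounded and the sequence $(\|b_i\|_k)$ is rapid.
\item[\rm (P2)] For every $h\in H$, the sequence $(P_ihP_i^{-1})_{i\geq 0}$ is negligible, and all its terms are supported in $B(1/4)$.
\end{enumerate}
\end{prop}

\subsection{Splitting a diffeomorphism into waves}

A {\em wave} is a map of the form $z\mapsto z+w(\langle\xi,z\rangle)$, where $\xi$ is a unit vector and $w:\R\to\R^2$ is smooth. We call a map $g$ {\em doubly periodic} if $g-\id$ is $\Z^2$-periodic.

\begin{lem}\label{lem waves}
Let $(g_n)$ be a sequence of doubly periodic diffeomorphisms satisfying {\em (R1)}. Then for all large $n$ we can write
$$g_n=\rho_n\,W_{n,\ell_n}\cdots W_{n,1},\qquad \ell_n\leq 9n^3,$$
where $(\rho_n)$ is a negligible sequence of doubly periodic diffeomorphisms, the $W_{n,l}$ are waves, and $\sum_l d_k(W_{n,l})\to 0$ as $n\to\infty$ for every $k$.
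\end{lem}

\noindent{\em Proof:} A smooth $\Z^2$-periodic map $v:\R^2\to\R^2$ is the sum of its real Fourier modes
$$v^p(z):=\mathrm{Re}\big(\hat v(p)\,e^{2\pi\sqrt{-1}\langle p,z\rangle}\big),\qquad p\in\Z^2,$$
and each $\id+v^p$ is a doubly periodic wave. Integration by parts gives $\|v^p\|_k\leq C\|v\|_{k+3}(1+|p|)^{-3}$, hence
\begin{equation}\label{eq fourier}
\sum_p\|v^p\|_k=O(\|v\|_{k+3}),\qquad \sum_{|p|>n}\|v^p\|_k=O(n^{-1}\|v\|_{k+3}).
\end{equation}
Let $\Pi_n(\id+v)$ be the composition, in any fixed order, of the waves $\id+v^p$ with $|p|\leq n$. There are at most $9n^2$ of them.

Suppose that $(\gamma_n)$ is a sequence of doubly periodic diffeomorphisms, and that for some $a\geq 1/2$ we have $d_k(\gamma_n)=O(n^{-a})$ for all $k$. By (\ref{eq fourier}) and Lemma \ref{lem calculus}(a),
$$\|\gamma_n-\Pi_n(\gamma_n)\|_k=O(n^{-2a}+n^{-1-a})=O(n^{-a-1/2})\qquad\mbox{for all }k.$$
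For large $n$, the map $\Pi_n(\gamma_n)$ is a diffeomorphism, and by Lemma \ref{lem calculus}(b) the derivatives of each positive order of its inverse are bounded independently of $n$. Therefore, the doubly periodic diffeomorphisms
$$\gamma_n':=\gamma_n\,\Pi_n(\gamma_n)^{-1}=\id+\big(\gamma_n-\Pi_n(\gamma_n)\big)\circ\Pi_n(\gamma_n)^{-1}$$
satisfy $d_k(\gamma'_n)=O(n^{-a-1/2})$ for all $k$.

Start with $\gamma_n=g_n$ and apply this procedure $j$ times. For $n$ large enough in terms of $j$, this expresses $g_n$ as a composition of at most $9jn^2$ waves followed by a doubly periodic map $\rho_n^{(j)}$. For fixed $j$ and $k$, the sum of the values of $d_k$ on these waves is $O(n^{-1/2})$, and $d_k(\rho_n^{(j)})=O(n^{-(j+1)/2})$. Choose positive integers $n_1<n_2<\cdots$ so that for $n\geq n_j$ the $j$-th decomposition is defined, the sum of the values of $d_j$ on its waves is at most $1/j$, and $d_j(\rho_n^{(j)})\leq n^{-j/2}$. Using the $j$-th decomposition for $n_j\leq n<n_{j+1}$, where necessarily $j\leq n$, we obtain the lemma. $\hfill\square$

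\subsection{Proof of Proposition \ref{prop moves}}

Let $(g_n)$ and $(\phi_n)$ be as in (R1) and (R2). After conjugating by a homothety, we may assume that $H$ and all the $g_n$ are supported in $B_0:=B(1/100)$. We apply Lemma \ref{lem waves} to the doubly periodic maps that agree with the $g_n$ on $[-1/2,1/2]^2$. For large $n$, this gives
\begin{equation}\label{eq split}
g_n=\rho_n\,W_{n,\ell_n}\cdots W_{n,1}\qquad\mbox{on }B_0.
\end{equation}
We will imitate each factor near the origin by a word whose letters are moves. The behavior of these words far from the origin is irrelevant, because a conjugate $PhP^{-1}$ depends only on the restriction of $P$ to the support of $h$. By a {\em partial product} of a word we mean the composition of its first few letters, in the order in which they are applied.

Fix a smooth function $\psi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$, and a smooth $1$-periodic function $u$ with $u(x)=x$ for $|x|\leq 1/4$. Fix an integer $q\geq 2$ so large that the maps
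$$F_s(x,y):=\Big(x+\frac{s\,y\,\psi(y)}{q},\,y\Big)\quad(|s|\leq 1),\qquad
c(x,y):=\Big(x,\,y-\frac{y\,\psi(y)}{q}\Big),$$
as well as $c^{-1}$, are moves. Put $\mu:=1-1/q$, so that $c(x,y)=(x,\mu y)$ for $|y|\leq 1$.

Let $(r_n)$ be given by Lemma \ref{lem scale} for the sequences $d_k(\phi_{n-1}h\phi_{n-1}^{-1})$, where $k\geq 1$ and $h\in H$. Let $m_n$ be the least integer with $\mu^{-m_n}\geq r_n$. Then $\mu^{-m_n}\leq 2r_n$, and $m_n=O(n)$ by (i). For $|s|\leq 1$, define
$$V_{n,s}(x,y):=\big(x,\;y+s\,\mu^{m_n}u(x)\,\psi(y)\big).$$
Notice that $d_k(V_{n,s})=O(1/r_n)$, uniformly in $s$.

\vs

{\bf Step 1: Shears.} For $(x,y)\in B(1/4)$ and $|s|\leq 1$, we have
\begin{equation}\label{eq shears}
F_s^{\,q}(x,y)=(x+sy,\,y),\qquad c^{-m_n}\,V_{n,s}\,c^{m_n}(x,y)=(x,\,y+sx).
\end{equation}
On $B(1/4)$, the partial products of these two words have the form $(x+lsy/q,\,y)$ with $0\leq l\leq q$, or one of the forms $(x,\mu^ly)$ and $(x,\mu^l(y+sx))$ with $0\leq l\leq m_n$. Each of these is a linear map $L$ whose operator norm satisfies $\|L\|\leq 2$ and $\|L^{-1}\|\leq 4r_n$.

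\vs

{\bf Step 2: Rotations.} For $|\theta|\leq\pi/2$, the identity
$$\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}=
\begin{pmatrix}1&-\tan\frac\theta2\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ \sin\theta&1\end{pmatrix}
\begin{pmatrix}1&-\tan\frac\theta2\\0&1\end{pmatrix}$$
expresses the rotation of angle $\theta$ as a product of three shears with $|s|\leq 1$. By Step 1, this rotation agrees on $B(1/32)$ with a word of length $O(n)$. Every partial product of this word agrees on $B(1/32)$ with a linear map $L$ such that
\begin{equation}\label{eq linear}
\|L\|\leq 8,\qquad \|L^{-1}\|\leq 16\,r_n.
\end{equation}

\vs

{\bf Step 3: Waves.} Let $W$ be one of the waves $W_{n,l}$, and let $\xi$ be its unit vector. There is a rotation $Q$ of angle in $[-\pi/2,\pi/2]$ that sends $\xi$ to $(0,\pm 1)$. Then $QWQ^{-1}=\id+a$, where $a$ depends only on $y$ and $\|a\|_k=O(d_k(W))$. We associate to $W$ the word that consists of the word for $Q$, then the single letter $\id+\psi(y)\,a$, and then the word for $Q^{-1}$. It sends $z$ to $W(z)$ whenever both of these points lie in $B(1/32)$.

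\vs

{\bf Step 4: The sequence of moves.} We define the {\em $n$-th block} as the concatenation of the words associated to $W_{n,1},\ldots,W_{n,\ell_n}$, followed by the letter $\id+\psi(y)(\rho_n-\id)$. Its length is $O(n^4)$. Fix $n_0$ so large that for $n>n_0$ the decomposition (\ref{eq split}) holds, all letters of the $n$-th block are moves, and $\sum_ld_0(W_{n,l})\leq 1/100$.

For $n>n_0$, the successive images of $B_0$ under the waves in (\ref{eq split}) stay inside $B(1/50)$. Hence the product of the $n$-th block agrees with $g_n$ on $B_0$. Moreover, each of its partial products agrees on $B_0$ with a diffeomorphism $\Lambda$ of $\R^2$ of the form
\begin{equation}\label{eq Lambda}
\Lambda=g_n\qquad\mbox{or}\qquad\Lambda=L\,W_{n,l}\cdots W_{n,1},
\end{equation}
where $0\leq l\leq\ell_n$ and $L$ is a linear map satisfying (\ref{eq linear}). In particular, $\Lambda(B_0)\subset B(1/4)$. By Lemmas \ref{lem calculus}(a) and \ref{lem waves}, the products $W_{n,l}\cdots W_{n,1}$ tend to the identity in every $C^k$ norm, uniformly in $l$. Thus, for each $k$ and all large $n$, the map $\Lambda$ satisfies the hypotheses of Lemma \ref{lem calculus}(b) on $\R^2$ with $A=O(r_n^2)$.

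Let $E_1,E_2,\ldots$ be the letters of the blocks $n_0+1,n_0+2,\ldots$, in the order in which they are applied. If $E_i$ lies in the $n$-th block, then $i=O(n^5)$. Consequently, a bound that is rapid in $n$ and uniform over the $n$-th block is also rapid in $i$.

The displacements of the letters $F_s$, $c^{\pm1}$ and $\id+\psi a$ depend only on $y$ and are bounded in every $C^k$ norm; for these letters we take $b_i:=0$. The displacements of the letters $V_{n,s}$ and $\id+\psi\cdot(\rho_n-\id)$ have rapid $C^k$ norms; for these we take $a_i:=0$. This proves (P1).

Finally, we check (P2) for the group $\phi_{n_0}H\phi_{n_0}^{-1}$, which is supported in $B_0$. All the $g_n$ preserve $B_0$. So if $E_i$ lies in the $n$-th block, then $P_i\phi_{n_0}=\Lambda\phi_{n-1}$ on $B_0$, with $\Lambda$ as in (\ref{eq Lambda}). For $h\in H$, it follows that
$$P_i\,(\phi_{n_0}h\phi_{n_0}^{-1})\,P_i^{-1}=\Lambda\,(\phi_{n-1}h\phi_{n-1}^{-1})\,\Lambda^{-1}$$
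on the whole plane. This map is supported in $\Lambda(B_0)\subset B(1/4)$. By Lemma \ref{lem calculus}(b), the value of $d_k$ on it is
$$O\big(r_n^{2C_k}\,d_k(\phi_{n-1}h\phi_{n-1}^{-1})\big),$$
which is rapid by (iii). $\hfill\square$

\begin{rem}
The second identity in (\ref{eq shears}) has no counterpart on the interval. It produces a shear of definite size that depends on $x$, out of a perturbation of size $1/r_n$ and only $O(\log r_n)$ moves whose displacements do not depend on $x$.
\end{rem}

\section{The embedding}
\label{sec embedding}

We now prove Theorem \ref{thm step}. We assume that $H$ has been conjugated as in Proposition \ref{prop moves}, and we keep the notation $E_j$, $a_j$, $b_j$, $P_j$ from its statement. In particular, $H$ is supported in $B:=B(1/4)$. We first let $G:=H\rtimes_\alpha\Z$ act on the plane with noncompact support. We then conjugate this action by performing the moves $E_1,E_2,\ldots$ farther and farther away along the $x$-axis, and finally we compactify this axis.

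\subsection{An action with noncompact support}

We start from the usual induced action, which also underlies the one-dimensional constructions of \cite{FF,JNR,EK}. Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-2,2]$ and vanishes outside $[-3,3]$, and put
$$f(x,y):=(x+\chi(y),\,y).$$
Since $f=T$ on the strip $|y|\leq 2$, the map $f$ commutes with every move. For $h\in H$, let $\tilde h$ be the diffeomorphism that equals $T^n\alpha^{-n}(h)\,T^{-n}$ on $T^n(B)$ for each $n\in\Z$, and is the identity elsewhere. The map $h\mapsto\tilde h$ is an injective homomorphism, and $f\tilde hf^{-1}=\widetilde{\alpha(h)}$. Moreover, $f^n\tilde h$ sends $B$ to $T^n(B)$. Hence these maps define a faithful action of $G$, and we identify $G$ with its image. We fix a finite symmetric generating set $S_H$ of $H$, and we let
$$S:=\{f,f^{-1}\}\cup\{\tilde h:h\in S_H\}.$$

From now on, $(r_j)$ denotes the sequence given by Lemma \ref{lem scale} for the rapid sequences
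$$\|b_j\|_k\qquad\mbox{and}\qquad d_k(P_{j-1}hP_{j-1}^{-1}),\qquad k\geq 1,\quad h\in S_H,$$
and (i), (ii), (iii) refer to this choice. We put
$$D_j(x,y):=(x/r_j,\,y).$$
Fix a smooth function $\beta:\R\to[0,1]$ with $|\beta'|\leq 4$ that vanishes on $(-\infty,1/3]$ and equals $1$ on $[2/3,\infty)$. For $s\in[0,1]$, define
$$\beta_j(x):=\beta\Big(\frac{|x|-r_j}{r_{j+1}-r_j}\Big),\qquad
M_{j,s}:=\id+\big(s+(1-s)\beta_j(x)\big)(a_j+b_j),$$
and let $M_j:=M_{j,0}$. Thus $M_{j,1}=E_j$, whereas $M_j$ switches the move $E_j$ on gradually as $|x|$ goes from $r_j$ to $r_{j+1}$. Since $r_{j+1}-r_j\geq 100$, we have $d_0(M_{j,s})\leq 1/10$ and $d_1(M_{j,s})\leq 1/4$. So each $M_{j,s}$ is a diffeomorphism. It equals the identity for $|y|\geq 2$, and
\begin{equation}\label{eq cutoff}
M_j=\id\ \mbox{ for }|x|\leq r_j+30,\qquad M_{j,s}^{-1}=E_j^{-1}\ \mbox{ for }|x|\geq r_{j+1}-30.
\end{equation}

\begin{lem}\label{lem moderate}
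For each $k\geq 1$, the derivatives of order $k$ of the map $(s,z)\mapsto D_jM_{j,s}D_j^{-1}(z)$ are $O(j^k)$. The Jacobian of $D_jM_{j,s}D_j^{-1}$ lies in $[1/4,9/4]$.
\end{lem}

\noindent{\em Proof:} The displacement of this map at the point $(X,y)$ is
$$\big(s+(1-s)\beta_j(r_jX)\big)\;D_j\big(a_j(y)+b_j(r_jX,y)\big).$$
By (i), we have $r_j/(r_{j+1}-r_j)\leq j$, so the derivatives of order at most $k$ of the first factor are $O(j^k)$. Those of the second factor are at most $\|a_j\|_k+r_j^k\|b_j\|_k$, which is bounded by (P1) and (iii). Finally, a linear conjugacy does not change the range of the Jacobian. $\hfill\square$

\vs

Fix $g\in S$. If $g=f^{\pm1}$, then $P_{j-1}gP_{j-1}^{-1}=g$, and we put $g_j:=g$. Suppose that $g=\tilde h$. Since $P_{j-1}$ commutes with $T$, property (P2) shows that $P_{j-1}gP_{j-1}^{-1}$ equals
\begin{equation}\label{eq pieces}
T^n\big(P_{j-1}\,\alpha^{-n}(h)\,P_{j-1}^{-1}\big)T^{-n}
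\end{equation}
on each disc $T^n(B)$, and is the identity elsewhere. In this case, we let $g_j$ be given by (\ref{eq pieces}) on the discs with $|n|\leq 3r_j$, and by the identity elsewhere. In both cases,
\begin{equation}\label{eq gj}
d_0(g_j)\leq 1,\qquad\mbox{and}\qquad g_j=P_{j-1}\,g\,P_{j-1}^{-1}\ \mbox{ for }|x|\leq r_{j+1}+30.
\end{equation}

\begin{lem}\label{lem local}
For each $g\in S$, the sequence $\Gamma_j:=D_jM_j\,g_j\,M_j^{-1}D_j^{-1}$ is negligible.
\end{lem}

\noindent{\em Proof:} By Lemmas \ref{lem moderate} and \ref{lem calculus}(b), it suffices to show that $(D_jg_jD_j^{-1})$ is negligible. For $g=f^{\pm1}$, this is the sequence of maps $(X,y)\mapsto(X\pm\chi(y)/r_j,\,y)$, which is negligible by (ii).

Let $g=\tilde h$. Since $\alpha$ has polynomial growth, there is an exponent $\nu$ such that for $|n|\leq 3r_j$ the element $\alpha^{-n}(h)$ is a product of $O(r_j^\nu)$ elements of $S_H$. By (iii), for large $j$ we may apply Lemma \ref{lem calculus}(a) to the conjugate of this product by $P_{j-1}$. As the discs $T^n(B)$ are disjoint, we obtain
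$$d_k(D_jg_jD_j^{-1})\leq r_j^k\,d_k(g_j)=O\Big(r_j^{k+\nu}\max_{h'\in S_H}d_{k+1}(P_{j-1}h'P_{j-1}^{-1})\Big).$$
This is rapid, again by (iii). $\hfill\square$

\subsection{A sequence of conjugacies}

For $i\geq 1$, define
$$\Theta_i:=\lim_{J\to\infty}M_J\cdots M_{i+1}M_i\,P_{i-1}.$$
In words, the first $i-1$ moves are performed everywhere, and the remaining ones only far from the origin. The product $M_{J-1}\cdots M_iP_{i-1}$ moves points by less than $J/10$, and $M_J$ is the identity for $|x|\leq 100J$. Hence, on each compact set, both the sequence above and the sequence of its inverses are eventually constant. Therefore, $\Theta_i$ is a diffeomorphism of $\R^2$, and it equals the identity for $|y|\geq 2$.

For fixed $i$, the plane is covered by the regions
$$Z_{i,i}:=\{|x|\leq r_{i+1}\},\qquad Z_{i,j}:=\{r_j\leq|x|\leq r_{j+1}\}\quad(j>i).$$
We also put $K_{i,s}:=M_{i,s}M_i^{-1}$. By (\ref{eq cutoff}), this map is supported in $\{|x|\leq r_{i+1},\ |y|\leq 2\}$.

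\begin{lem}\label{lem zones}
We have $\Theta_{i+1}=K_{i,1}\Theta_i$. Moreover, for $g\in S$ and $j\geq i$,
$$\Theta_i\,g\,\Theta_i^{-1}=M_j\,g_j\,M_j^{-1}\qquad\mbox{on a neighborhood of }Z_{i,j}.$$
\end{lem}

\noindent{\em Proof:} For $l>i$, the maps $K_{i,1}$ and $M_l$ have disjoint supports, hence they commute. Since $K_{i,1}M_iP_{i-1}=E_iP_{i-1}=P_i$, the first claim follows.

We next show that
\begin{equation}\label{eq inverse}
\Theta_i^{-1}(z)=(M_jP_{j-1})^{-1}(z)\qquad\mbox{whenever }\ \mathrm{dist}(z,Z_{i,j})\leq 10.
\end{equation}
By (\ref{eq cutoff}), such a point $z$ is fixed by $M_l$ for all $l>j$, so that $\Theta_i^{-1}(z)=P_{i-1}^{-1}M_i^{-1}\cdots M_j^{-1}(z)$. This is (\ref{eq inverse}) if $j=i$. If $j>i$, then the point $M_j^{-1}(z)$ satisfies $|x|\geq r_j-11$. By (\ref{eq cutoff}), the map $M_{j-1}^{-1}$ acts on it as $E_{j-1}^{-1}$, and the image satisfies $|x|\geq r_j-12\geq r_{j-1}$. Continuing in this way, we may replace $M_l^{-1}$ by $E_l^{-1}$ for $l=j-1,\ldots,i$, which gives (\ref{eq inverse}).

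Now suppose that $\mathrm{dist}(z,Z_{i,j})\leq 1$, and let $z':=M_jg_jM_j^{-1}(z)$. By (\ref{eq gj}), we have $\mathrm{dist}(z',Z_{i,j})\leq 3$ and $z'=(M_jP_{j-1})\,g\,(M_jP_{j-1})^{-1}(z)$. Applying (\ref{eq inverse}) to both $z$ and $z'$, we obtain $\Theta_i^{-1}(z')=g\,\Theta_i^{-1}(z)$, as claimed. $\hfill\square$

\subsection{Compactification and end of the proof}

Let
$$\sigma(X):=\arctan(\arcsinh X),\qquad\Sigma(X,y):=(\sigma(X),y).$$
Then $\Psi_i:=\Sigma D_i\Theta_i$ is a diffeomorphism from $\R^2$ onto the strip $\Omega:=\{|x|<\pi/2\}$. For $g\in G$, we define $\iota_i(g)$ to be $\Psi_i\,g\,\Psi_i^{-1}$ on $\Omega$ and the identity outside $\Omega$. Each $\iota_i$ is a faithful action of $G$ by bijections of the plane, and it is trivial outside the bounded set
$$\Omega_0:=(-\pi/2,\pi/2)\times[-3,3].$$

\begin{lem}\label{lem smooth}
Each $\iota_i$ is an embedding of $G$ into $\Diffc(\R^2)$. For every $g\in G$, the sequence $(\iota_i(g))_{i\geq 1}$ is negligible.
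\end{lem}

\noindent{\em Proof:} Since $S$ is a symmetric generating set, it suffices to show for $g\in S$ that the maps $\iota_i(g)$ are smooth and form a negligible sequence.

The sets $\Sigma D_i(Z_{i,j})$, $j\geq i$, cover $\Omega$. Let $p$ be a point of $\Sigma D_i(Z_{i,j})$. By Lemma \ref{lem zones}, near $p$ we have $\iota_i(g)=\Phi\,\Gamma_j\,\Phi^{-1}$, where
$$\Phi(X,y):=\Sigma D_iD_j^{-1}(X,y)=(\sigma(\lambda X),y),\qquad\lambda:=r_j/r_i\in[1,2^j].$$
The point $z:=\Phi^{-1}(p)$ lies in $D_j(Z_{i,j})$. We choose a convex open set $U$ containing the open disc of radius $1/2$ around $z$, as follows.

\vs

{\bf Case 1:} $j=i$. The point $z$ satisfies $|X|\leq 2$, and we take $U:=\{|X|<3\}$. Here $\Phi=\Sigma$ does not depend on $i$.

\vs

{\bf Case 2:} $j>i$. The point $z$ satisfies $1\leq|X|\leq 2$, and we let $U$ be the component of $\{1/2<|X|<3\}$ that contains it. The derivative of $X\mapsto\arcsinh(\lambda X)$ is $(\lambda^{-2}+X^2)^{-1/2}$. On $U$, this function is at least $10^{-1/2}$, and it is bounded together with each of its derivatives, uniformly in $\lambda\geq 1$. Besides, $|\arcsinh(\lambda X)|=O(j)$ on $U$. Finally, $\arctan$ has bounded derivatives of all orders, and $\arctan'(t)=1/(1+t^2)$.

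\vs

In both cases, $\Phi$ satisfies the hypotheses of Lemma \ref{lem calculus}(b) on $U$ with $A=Cj^2$, where $C$ depends only on $k$. By Lemma \ref{lem local}, there is $j_k$ such that $d_k(\Gamma_j)<1/2$ for $j\geq j_k$. For such $j$ we have $\Gamma_j(z)\in U$, and therefore
\begin{equation}\label{eq final}
|\iota_i(g)-\id|_{k,p}\leq\eta_{j,k}:=(Cj^2)^{C_k}d_k(\Gamma_j)\qquad\mbox{for all }p\in\Sigma D_i(Z_{i,j}).
\end{equation}
The sequence $(\eta_{j,k})_j$ is rapid, and it does not depend on $i$.

Fix $i$. As $p\in\Omega$ approaches $\partial\Omega$, the corresponding index $j$ tends to infinity. By (\ref{eq final}), the map $\iota_i(g)-\id$ and each of its derivatives tend uniformly to zero at $\partial\Omega$. Hence its extension by zero is of class $C^\infty$. Moreover, for $i\geq j_k$ we get $d_k(\iota_i(g))\leq\sup_{j\geq i}\eta_{j,k}$, which is rapid in $i$. $\hfill\square$

\vs

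It remains to show that $\iota_1(G)$ is rapidly reducible. In view of Lemma \ref{lem smooth}, it suffices to find isotopies $(\gamma_{i,s})$ that satisfy the support and derivative conditions of Lemma \ref{lem subdivision}, and such that
\begin{equation}\label{eq conj}
\gamma_{i,1}\,\iota_i(g)\,\gamma_{i,1}^{-1}=\iota_{i+1}(g)\qquad\mbox{for all }g\in G.
\end{equation}
By Lemma \ref{lem zones}, on $\Omega$ we have
\begin{equation}\label{eq factors}
\Psi_{i+1}\Psi_i^{-1}=\big(\Sigma\,D_{i+1}D_i^{-1}\,\Sigma^{-1}\big)\circ\big(\Sigma\,D_iK_{i,1}D_i^{-1}\,\Sigma^{-1}\big).
\end{equation}
We treat the two factors separately.

The map $D_{i+1}D_i^{-1}$ is the time-$\tau_i$ map of the vector field $-X\,\partial_X$, where $\tau_i:=\log(r_{i+1}/r_i)\in[0,1]$. The image of this vector field under $\Sigma$ is
$$-\cos^2(x)\,\tanh(\tan x)\;\partial_x.$$
The function $\tanh(\tan x)$ extends smoothly to $\R$ by the constants $\pm 1$ for $\pm x\geq\pi/2$. Hence there is a smooth, compactly supported vector field on $\R^2$ that agrees with the one above on $\Omega_0$. Let $(Y^\tau)$ be its flow. This flow does not depend on $i$, it preserves $\Omega_0$, and $Y^{\tau_i}$ agrees on $\Omega_0$ with the left factor in (\ref{eq factors}).

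For the right factor, notice that
$$D_iK_{i,s}D_i^{-1}=\big(D_iM_{i,s}D_i^{-1}\big)\big(D_iM_iD_i^{-1}\big)^{-1}$$
is an isotopy that starts at the identity and is supported in $[-2,2]^2$. By Lemmas \ref{lem moderate} and \ref{lem calculus}(b), its derivatives of each positive order in $(s,z)$ are bounded by a polynomial in $i$, and its Jacobian is at least $1/9$. Let $\kappa_{i,s}$ be its conjugate by $\Sigma$, extended by the identity outside $\Omega$. This isotopy is supported in the fixed compact set $\Sigma([-2,2]^2)\subset\Omega_0$. It therefore also has polynomially bounded derivatives, and its Jacobian is uniformly bounded away from zero.

We define $\gamma_{i,s}:=Y^{s\tau_i}\kappa_{i,s}$. These isotopies satisfy the support and derivative conditions of Lemma \ref{lem subdivision}. The map $\gamma_{i,1}$ preserves $\Omega_0$, and by (\ref{eq factors}) it agrees with $\Psi_{i+1}\Psi_i^{-1}$ on this set. Since both $\iota_i$ and $\iota_{i+1}$ are trivial outside $\Omega_0$, we obtain (\ref{eq conj}). Thus $\gamma_{i,1}\cdots\gamma_{1,1}$ conjugates $\iota_1(g)$ to $\iota_{i+1}(g)$, so (R2) holds by Lemma \ref{lem smooth}. By Lemma \ref{lem subdivision}, the group $\iota_1(G)\simeq H\rtimes_\alpha\Z$ is rapidly reducible.

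Theorem \ref{thm step} is now proved, and with it Theorems A and B and the Corollary. $\hfill\square$

\begin{small}
\begin{thebibliography}{99}

\bibitem{BGH} {\sc P. Berger, N. Gourmelon \& M. Helfter.} Every diffeomorphism is a total renormalization of a close to identity map. arXiv:2210.09064.

\bibitem{CJN} {\sc G. Castro, E. Jorquera \& A. Navas.} Sharp regularity for certain nilpotent group actions on the interval. {\em Math. Ann.} {\bf 359} (2014), 101--152.

\bibitem{GOD} {\sc B. Deroin, A. Navas \& C. Rivas.} {\em Groups, Orders, and Dynamics.} arXiv:1408.5805.

\bibitem{ET} {\sc D. Epstein \& W. Thurston.} Transformation groups and natural bundles. {\em Proc. London Math. Soc.} {\bf 38} (1979), 219--236.

\bibitem{EK} {\sc M. Escayola \& V. Kleptsyn.} Critical regularity of nilpotent groups acting on one-dimensional compact manifolds. arXiv:2603.28185.

\bibitem{ER} {\sc M. Escayola \& C. Rivas.} On the critical regularity of nilpotent groups acting on the interval: the metabelian case. arXiv:2305.00342.

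\bibitem{FR} {\sc M. Falk \& R. Randell.} Pure braid groups and products of free groups. {\em Contemp. Math.} {\bf 78} (1988), 217--228.

\bibitem{FF} {\sc B. Farb \& J. Franks.} Groups of homeomorphisms of one-manifolds III: nilpotent subgroups. {\em Ergodic Theory Dynam. Systems} {\bf 23} (2003), 1467--1484.

\bibitem{FRV} {\sc S. Firmo, J. Rib\'on \& J. Velasco.} Fixed points for nilpotent actions on the plane and the Cartwright-Littlewood theorem. arXiv:1306.0232.

\bibitem{FH} {\sc J. Franks \& M. Handel.} Area preserving group actions on surfaces. {\em Geom. Topol.} {\bf 7} (2003), 757--771.

\bibitem{ghys} {\sc \'E. Ghys.} Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e. {\em Bol. Soc. Brasil. Mat.} {\bf 24} (1993), 137--178.

\bibitem{JNR} {\sc E. Jorquera, A. Navas \& C. Rivas.} On the sharp regularity for arbitrary actions of nilpotent groups on the interval: the case of $N_4$. {\em Ergodic Theory Dynam. Systems} {\bf 38} (2018), 180--194.

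\bibitem{mccarthy} {\sc A. McCarthy.} Rigidity of trivial actions of abelian-by-cyclic groups. {\em Proc. Amer. Math. Soc.} {\bf 138} (2010), 1395--1403.

\bibitem{morris} {\sc D. W. Morris.} Amenable groups that act on the line. {\em Algebr. Geom. Topol.} {\bf 6} (2006), 2509--2518.

\bibitem{parkhe} {\sc K. Parkhe.} Nilpotent dynamics in dimension one: structure and smoothness. {\em Ergodic Theory Dynam. Systems} {\bf 36} (2016), 2258--2272.

\bibitem{PT} {\sc J. Plante \& W. Thurston.} Polynomial growth in holonomy groups of foliations. {\em Comment. Math. Helv.} {\bf 51} (1976), 567--584.

\bibitem{thurston} {\sc W. Thurston.} A generalization of the Reeb stability theorem. {\em Topology} {\bf 13} (1974), 347--352.

\bibitem{turaev} {\sc D. Turaev.} Maps close to identity and universal maps in the Newhouse domain. {\em Comm. Math. Phys.} {\bf 335} (2015), 1235--1277.

\end{thebibliography}
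\end{small}

\end{document}
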